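\documentclass[letterpaper,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sW}{\mathcal{W}}
\new\gg{\mathfrak{g}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Kn}{K_{\mathrm{num}}}
\newcommand{\Uhl}{M^{\mathrm{Uhl}}}
\newcommand{\Gies}{M^{\mathrm{G}}}
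\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lct}{lct}

\title[Singularities of the Uhlenbeck compactification]{Rational singularities and vanishing for the Uhlenbeck compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,H)$ be a smooth complex projective surface with a very ample divisor. Tajakka showed that the Bridgeland moduli space $M^\si(v)$ on the vertical wall carries an ample determinantal line bundle $L$ and receives a bijective morphism from the Uhlenbeck compactification. In every rank $r\ge2$, and for all but finitely many classes $v$ up to twist, we prove that $M^\si(v)$ has rational singularities, that $L^k$ has no higher cohomology when $k\ge1$ and $kH-K_X$ is ample, and that the bijection is an isomorphism. For a generic polarization the singularities are Gorenstein and canonical. Nothing is assumed about the surface or about the vanishing of obstructions. In particular, if $K_X$ is ample, the moduli spaces of semistable sheaves with fixed determinant and large discriminant are of general type in every rank $r\ge2$.
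\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study the singularities of the Bridgeland moduli spaces on the vertical wall of an arbitrary smooth complex projective surface $X$, and the cohomology of their natural polarization. The results apply equally to the Uhlenbeck compactification.

\subsection*{Classical background}

Fix a very ample divisor $H$ and a class $v\in\Kn(X)$ of rank $r\ge2$ and discriminant $\De=2rc_2-(r-1)c_1^2$. The moduli space of $\mu$-stable bundles of class $v$ has two standard compactifications. One is the Gieseker space $\Gies(v)$. The other is the Uhlenbeck space $\Uhl(v)$, constructed algebraically by Li \cite{li93}, whose points are pairs consisting of a $\mu$-polystable bundle and an effective $0$-cycle.

The obstructions to deforming a sheaf $E$ are dual to its \emph{Higgs fields}, by which we mean the trace-free maps $E\to E\otimes K_X$. When $K_X$ has sections, these can occur however large $\De$ is. Gieseker--Li \cite{GL} and O'Grady \cite{OG} proved that for $\De\gg0$ they occur only in high codimension, and deduced that $\Gies(v)$ is normal. A codimension bound does not decide whether the singularities are rational. That is the property needed to apply vanishing theorems or to compute the Kodaira dimension.

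\subsection*{Bridgeland stability}

Let $\si$ be a stability condition on the vertical wall for $v$, and let $M^\si(v)$ be the good moduli space of $\si$-semistable objects. The main theorem of \cite{taj} says that $M^\si(v)$ is projective, that the Bayer--Macr\`i class is ample, and that there is a bijective morphism
\[ \Phi:\Uhl(v)\to M^\si(v). \]
The Bayer--Macr\`i class is a positive multiple of the Donaldson line bundle $L$, whose normalization is recalled in Section \ref{sec:wall}. The first question left open in \cite{taj} asks for the local geometry of $M^\si(v)$, and whether $\Phi$ is an isomorphism.

\subsection*{Statement of results}

We answer this question for large discriminant, and we strengthen ampleness to a vanishing theorem whose range does not depend on $v$. One assertion uses the following condition.
\begin{itemize}
\item[$(*)$] If $E$ is $\mu$-semistable of class $v$ and $0\ne F\subset E$ has the same slope, then $K_X\cdot c_1(F)/\rk F=K_X\cdot c_1(E)/r$.
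\end{itemize}
It holds if $H$ lies on no wall for $v$ in the ample cone, if $r$ and $H\cdot c_1(v)$ are coprime, or if $K_X$ is numerically proportional to $H$. The next statement collects Theorems \ref{thm:stack}, \ref{thm:rational}, \ref{thm:vanishing} and \ref{thm:iso}.

\begin{thm}\label{thm:main}
Let $X$ be a smooth complex projective surface, $H$ a very ample divisor, and $r\ge2$. There is a constant $\De_0=\De_0(X,H,r)$ such that the following hold for every class $v$ of rank $r$ with $\De(v)\ge\De_0$.
\begin{enumerate}[(a)]
\item The stack of $\mu$-semistable sheaves of class $v$ is a local complete intersection with terminal singularities.
\item The projective scheme $M^\si(v)$ is normal and has rational singularities. Under $(*)$ it is Gorenstein with canonical singularities, and $\Gies(v)\to M^\si(v)$ is crepant.
\item If $k\ge1$ and $kH-K_X$ is ample, then
\[ H^i(M^\si(v),L^k)=0\qquad\text{for all } i>0. \]
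\item The morphism $\Phi:\Uhl(v)\to M^\si(v)$ is an isomorphism.
\end{enumerate}
\end{thm}

The moduli spaces are empty if $\De<0$. Up to tensoring with line bundles, only finitely many classes of rank $r$ have $0\le\De<\De_0$. Some exceptions are unavoidable, since $M^\si(v)$ need not be normal (Remark \ref{rmk:small}).

A subscript $Q$ will mean that the determinant is fixed to be $Q$.

\begin{cor}\label{cor:kodaira}
Suppose that $K_X$ is ample. For every $H$ and every $r\ge2$, the space $\Gies_Q(v)$ is of general type once $\De(v)$ is large enough. If $H$ is a multiple of $K_X$, its canonical model is $M^\si_Q(v)$.
\end{cor}

The heart of the paper is part (a). Near a semistable sheaf, the stack is cut out of a smooth space by a number of equations that is bounded independently of $\De$. By a count of jets, it is enough to show that the locus of sheaves with a Higgs field has large log canonical threshold. This is immediate when the equations have quadratic parts of large rank. When they do not, we show that the sheaf degenerates, through sheaves with bounded obstruction spaces, to a sum $\bigoplus L_i\otimes I_{Z_i}$ in which some $Z_i$ has large length $n$. There we move $Z_i$ in its Hilbert scheme. The persistence of a Higgs field then forces many power sums of the coordinates of the $n$ points to vanish, and this gives a threshold that tends to infinity with $n$.

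Parts (b) and (c) follow from (a) by varying the polarization in the direction of $-K_X$. Part (d) is a consequence of normality.

\subsection*{Relation to previous work}

\begin{itemize}
\item The projectivity statement of \cite{taj} has been extended to whole components of the stability manifold, in all dimensions, by Nuer--Tajakka--Tirabassi \cite{NTT} and Mizuno--Yoshida \cite{MY}. The description of the closed points on the vertical wall is extended to twisted surfaces in \cite{NTT2}. These results do not control singularities, or the cohomology of a given power of $L$.
\item For stable sheaves of large discriminant, normality and the complete intersection property are due to Gieseker--Li and O'Grady \cite{GL,OG}, after work of Donaldson, Friedman and Zuo. See \cite[Chapter 9]{HL}. What is new in (a) is that the singularities are terminal, hence rational. As far as we know, rationality was open for arbitrary $X$.
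\item Li \cite{li94} proved that rank two moduli spaces with large $c_2$ on a minimal surface of general type are of general type, assuming a reduced canonical curve and a parity condition. Corollary \ref{cor:kodaira} requires $K_X$ to be ample, but it has no other hypothesis and covers all ranks.
\item Yamada \cite{yam} obtained canonical singularities for stable sheaves on Enriques surfaces from the rank of the quadratic part of the obstruction map. Lemma \ref{lem:hessian} uses the same idea. Musta\c{t}\u{a}'s jet criterion \cite{mus01} was applied to moduli problems by Budur \cite{bud} and Vernet \cite{ver}, in situations governed by the moment map of a quiver, such as sheaves on K3 surfaces. Proposition \ref{prop:criterion} is in the spirit of the criterion of Cluckers--Musta\c{t}\u{a} \cite{CM} for hypersurfaces.
\item The numbers $\chi(\Gies_Q(v),L^k)$ are $K$-theoretic Donaldson invariants \cite{GNY}. Under $(*)$, parts (b) and (c) show that in the stated range they are dimensions of spaces of sections, on any surface.
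\end{itemize}

\subsection*{Open questions}

\begin{itemize}
\item We do not compute $\De_0$. How does the best constant grow with $r$?
\item We prove that the stack of $\si$-semistable objects is a normal local complete intersection for $\De\gg0$. Are its singularities rational, like those of its good moduli space?
\item Does Corollary \ref{cor:kodaira} extend to all minimal surfaces of general type?
\end{itemize}

\section{Moduli of semistable objects}

This section fixes notation and records the results that we import. The data $X$, $H$ and $r\ge2$ are fixed throughout, and all constants may depend on them. We write $K=K_X$ and abbreviate ``local complete intersection'' to lci.

\subsection{Torsion-free sheaves}

The slope of a torsion-free sheaf is $\mu(E)=H\cdot c_1(E)/\rk E$. Its \textbf{spread} is $\mu_{\max}(E)-\mu_{\min}(E)$. We use the following facts from \cite[Sections 3.1, 3.3, 7.1]{HL}.
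\begin{itemize}
\item Tensor products of $\mu$-semistable bundles are $\mu$-semistable.
\item (Le Potier--Simpson) The number $h^0(E)$ is bounded in terms of $\rk E$ and an upper bound for $\mu_{\max}(E)$.
\item (Flenner) If $k$ is large in terms of the rank, a $\mu$-semistable sheaf is semistable on a general curve in $|kH|$.
\end{itemize}
By the first two facts, for each integer $\tau\ge0$ there is an integer $e(\tau)\ge1$ that bounds the dimension of the space of Higgs fields of any torsion-free sheaf of rank $r$ and spread at most $\tau$.

\subsection{The vertical wall}\label{sec:wall}

Let $\sM^\si(v)$ be the stack of $\si$-semistable objects of class $v$, with the shift convention of \cite[Section 2.3]{taj}. It contains the stack $\sM^\mu(v)$ of $\mu$-semistable sheaves as an open substack. Let $\sE$ be the universal complex, and let $p,q$ be the projections of $\sM^\si(v)\times X$. For a divisor $D$ and a fixed point $x\in X$, put
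\[ h_D=1-[\Oh(-D)],\qquad u_D=-r\,h_D+\chi(v\cdot h_D)[\Oh_x], \]
and $\sL_D=\det Rp_*(\sE\otimes q^*u_D)$. The class $u$ of \cite{taj} is numerically $H^2$ times $u_H$.

\begin{thm}[{\cite[Proposition 2.2, Theorems 6.9 and 7.1]{taj}}]\label{thm:taj}\leavevmode
\begin{enumerate}[(i)]
\item The objects of $\sM^\si(v)$ are the complexes $E$ of class $v$ that lie in a triangle $F\to E\to T[-1]$, with $F$ a $\mu$-semistable sheaf and $T$ a sheaf of finite length. The stable summands of polystable objects are $\mu$-stable bundles and objects $\Oh_p[-1]$.
\item The line bundle $\sL_H$ descends to an ample line bundle $L$ on the projective good moduli space $M^\si(v)$.
\item The Uhlenbeck space $\Uhl(v)$ is the $\Proj$ of the section ring on $\sM^\mu(v)$ of a line bundle pulled back from an ample line bundle on $M^\si(v)$. Restriction of sections defines a bijective morphism $\Phi:\Uhl(v)\to M^\si(v)$.
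\end{enumerate}
\end{thm}

A line bundle descends to a good moduli space when the stabilizers of the closed points act trivially on it \cite[Theorem 10.3]{alp}. By \cite[Proposition 4.2]{taj} and Riemann--Roch, this holds for $\sL_D$ if every stable summand $F$ of a closed point satisfies
\begin{equation}\label{eq:descent}
D\cdot\big(r\,c_1(F)-\rk(F)\,c_1(v)\big)=0 .
\end{equation}
The same criterion applies to stacks of Gieseker-semistable sheaves.

\subsection{Fixing the determinant}\label{sec:det}

For a line bundle $Q$, let $\sM^\si_Q(v)$ and $\sM^\mu_Q(v)$ be the stacks of objects $E$ equipped with an isomorphism $\det E\cong Q$. Their expected dimension is
\[ d(v)=\De(v)-(r^2-1)\chi(\Oh_X). \]
The good moduli space $M^\si_Q(v)$ is the fiber of $\det:M^\si(v)\to\Pic X$ over $Q$. When the determinant is fixed, a $0$-cycle of degree zero has trivial determinantal line bundle. Hence $\sL_{D+D'}\cong\sL_D\otimes\sL_{D'}$.

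Base change along the map $\Pic^0X\to\Pic X$, $P\mapsto Q\otimes P^r$, gives a finite \'etale morphism
\begin{equation}\label{eq:cover}
M^\si_Q(v)\times\Pic^0X\to M^\si(v),\qquad (E,P)\mapsto E\otimes P.
\end{equation}
Finitely many of these cover $M^\si(v)$. There are similar covers of $\Gies(v)$, and similar smooth covers of the stacks. We may therefore fix the determinant whenever we study singularities.

\subsection{Local equations}\label{sec:local}

The derived stack of perfect complexes of rank $r$ and determinant $Q$ has tangent complex $R\Hom(E,E)_0[1]$ at $E$, where the subscript denotes the trace-free part \cite{STV}. It is quasi-smooth wherever $\Ext^{>2}(E,E)=0$. There, its smooth charts are locally derived zero loci of functions on a smooth variety, and the functions can be taken to have zero differential at a given point \cite[Theorem 4.1]{BBJ}.

Let $\sT_Q$ be the stack of all torsion-free sheaves of rank $r$ and determinant $Q$. For $E\in\sT_Q$ we obtain a smooth variety $Y$, a closed subscheme
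\[ V=\{f_1=\dots=f_e=0\}\subset Y,\qquad e=\ext^2(E,E)_0, \]
and a smooth morphism $V\to\sT_Q$ that sends a point $o$ with $df(o)=0$ to $E$. The cokernel of $df:T_Y|_V\to\Oh_V^e$ is $R^2p_*R\sHom(\sE,\sE)_0$. By Serre duality, for any affine $S\to V$ the Higgs fields of $\sE_S$ correspond functorially to the vectors $y\in\Oh(S)^e$ with $\sum y_i\,df_i|_S=0$. Thus
\[ P=\Big\{f_1=\dots=f_e=0,\ \sum y_i\,df_i=0\Big\}\subset Y\times\p^{e-1} \]
parameterizes points of $V$ together with a line of Higgs fields. We fix such a chart for every $E$.

\section{A criterion for terminal singularities}

In this section we reduce the study of $V$ to a lower bound for the log canonical threshold of $P$.

\subsection{Log canonical thresholds}

Let $Z$ be a closed subscheme of a smooth variety $Y$. The threshold $\lct_y(Y,Z)$ depends only on the completions at $y$, is lower semicontinuous in $y$, and does not decrease when $Z$ shrinks. It equals the codimension if $Z$ is smooth at $y\in Z$, and it is $\infty$ if $y\notin Z$. Write $J_m$ for the scheme of $m$-jets. We need three further properties, all of which follow from \cite{mus02}.
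\begin{itemize}
\item[(L1)] For a morphism $g:Y'\to Y$ of smooth varieties, $\lct_{g(y')}(Y,Z)\ge\lct_{y'}(Y',g^{-1}Z)$. (Apply the restriction theorem to the graph of $g$.)
\item[(L2)] $\lct_{(y,y')}(Y\times Y',Z\times Z')=\lct_y(Y,Z)+\lct_{y'}(Y',Z')$.
\item[(L3)] $\lct(Y,Z)=\dim Y-\sup_m\dim J_m(Z)/(m+1)$. In particular, $\dim Y-\lct_y(Y,Z)$ depends only on the germ $(Z,y)$.
\end{itemize}
For a nonzero Higgs field $\phi$ of $E\in\sT_Q$, we set
\[ c(E,\phi)=\lct_{(o,[\phi])}(Y\times\p^{e-1},P). \]

\subsection{Counting jets}

Call $E$ \textbf{good} if, near $E$, the stack $\sT_Q$ is a normal lci of the expected dimension with terminal singularities. This is an open condition.

\begin{prop}\label{prop:criterion}
If $c(E,\phi)\ge5\ext^2(E,E)_0$ for every nonzero Higgs field $\phi$, then $E$ is good.
\end{prop}

\begin{proof}
We may assume $e\ge1$. Shrink $Y$ so that it has \'etale coordinates and $\lct(Y\times\p^{e-1},P)\ge5e$. Let $\Sigma\subset V$ be the locus where $df$ is not surjective. We claim that for all $m\ge0$, the jets in $J_m(V)$ centered on $\Sigma$ have codimension at least $e(m+1)+2$ in $J_m(Y)$.

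For such a jet $\gamma$, let $a\in\{1,\dots,m+1\}$ be maximal such that $\sum y_i\,df_i(\gamma)\equiv0\bmod t^a$ for some $y\in\C[[t]]^e$ with $y(0)\ne0$. Modulo $t^a$, the pair $(\gamma,[y])$ is a jet of $P$. By (L3), the truncations $\gamma\bmod t^a$ therefore have codimension at least $a(5e-(e-1))=a(4e+1)$ in $J_{a-1}(Y)$.

If $m>2a$, there are further conditions. Lift one such jet to an arc $\gamma_0$ in $Y$, and consider the jets $\gamma_0+t^{a+1}z$. Taylor expansion gives
\[ f(\gamma_0+t^{a+1}z)\equiv t^{a+1}df(\gamma_0)z+t^{2a+2}g(z)\mod t^{m+1}. \]
The elementary divisors of $df(\gamma_0)$ are $t^{a_1},\dots,t^{a_e}$, with all $a_i\le a$. After invertible linear changes over $\C[[t]]$, the equations of $J_m(V)$ thus imply congruences
\[ z_i+t\,\tilde g_i(z)\equiv0\mod t^{m-2a},\qquad i=1,\dots,e. \]
These determine recursively the first $m-2a$ coefficients of $z_1,\dots,z_e$ from the remaining coefficients. So they impose $e(m-2a)$ conditions on each fiber of $J_m(Y)\to J_a(Y)$. Whether or not $m>2a$, the total codimension is at least
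\[ a(4e+1)+e(m-2a)=em+a(2e+1)\ge e(m+1)+2, \]
as claimed.

Now $J_m(V)$ is cut out of $J_m(Y)$ by $e(m+1)$ equations, and it is smooth of this codimension over $V\setminus\Sigma$. By the claim, it is an lci that is regular in codimension one, hence normal. A normal lci variety whose jet schemes are all normal has terminal singularities \cite[Theorem 1.3]{EM}.
\end{proof}

The simplest lower bound for $c(E,\phi)$ comes from first-order deformations. Let $\rho(E,\phi)$ be the rank of
\[ [\phi,-]:\Ext^1(E,E)\to\Ext^1(E,E\otimes K). \]

\begin{lem}\label{lem:hessian}
We have $c(E,\phi)\ge\rho(E,\phi)$.
\end{lem}

\begin{proof}
The space $T_oY=T_oV$ surjects onto $\Ext^1(E,E)_0$, and $[\phi,-]$ kills the complementary summand $H^1(\Oh_X)$. If $\phi$ extends along a first-order deformation $\xi$, then $[\phi,\xi]=0$. So the tangent space of $P$ at $(o,[\phi])$ has codimension at least $\rho(E,\phi)$. Locally, $P$ is then contained in a smooth subvariety of that codimension.
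\end{proof}

\section{Sums of sheaves of rank one}

Here we bound $c(E,\phi)$ from below when $E$ is a sum of twisted ideal sheaves. For such sheaves $\rho(E,\phi)$ can stay bounded as the discriminant grows, so higher-order deformations are needed.

\subsection{Subschemes of a curve}

We begin with an estimate on the Hilbert scheme of points.

\begin{lem}\label{lem:hilb}
Let $U\subset X$ be an affine open set, $Z\subset U$ a subscheme of length $n\ge1$, and $g\in\Oh(U)$ a function of order at most $m$ at each point of $Z$, where $m\ge1$. Let $W_g\subset U^{[n]}$ be the subscheme defined by $g|_{Z'}=0$. Then
\[ \lct_Z(U^{[n]},W_g)\ge\frac{n}{m+\sqrt n}. \]
\end{lem}

\begin{proof}
We may assume that $m$ is an integer. For $w\in\Oh(U)$, the function $Z'\mapsto\tr(gw\,|\,\Oh_{Z'})$ vanishes on $W_g$. It is pulled back from the function $\sum_i(gw)(x_i)$ on the symmetric product $S^nU$. Let $\ga$ be the ideal on $S^nU$ generated by these functions. The Hilbert--Chow morphism is crepant, and $U^n\to S^nU$ is \'etale in codimension one. By \cite[Lemma 2.30, Proposition 5.20]{KM}, it suffices to bound the threshold of $\ga\Oh_{U^n}$ at a point over the cycle $\sum n_pp$ of $Z$.

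Pass to completions. Then $w$ may be prescribed independently at the different points $p$. Choose a smooth curve germ at each $p$ on which $g$ has order at most $m$, and restrict to the corresponding product of $n$ curve germs. In the variables $z_1,\dots,z_{n_p}$ that belong to $p$, the restricted ideal contains the power sums $s_j=\sum z_i^j$ for all $j\ge m$. Put $b=\lceil\sqrt n\,\rceil$ and $\delta=m+b-1\le m+\sqrt n$. By (L1) and (L2), it is enough to prove
\[ \lct_0\big(\C^{n_p},(s_m,\dots,s_\delta)\big)\ge n_p/\delta. \]

At a nonzero common zero of these $b$ power sums, the $z_i$ take more than $b$ distinct nonzero values. Otherwise the Vandermonde determinant would force the multiplicities of the values to vanish. The Jacobian matrix $(jz_i^{j-1})$ therefore has rank $b$ at such a point. Hence the $s_j$ define a subscheme of $\p^{n_p-1}$ that is empty or smooth of codimension $b$.

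Blow up the origin. The exceptional divisor $D$ has discrepancy $n_p-1$. The pullback of our ideal contains $\Oh(-\delta D)\cdot I_S$, where $S$ is empty or smooth of codimension $b$ and transverse to $D$. The threshold is thus at least $\min(n_p/\delta,b)$. This equals $n_p/\delta$, because $n_p/\delta\le n/b\le b$.
\end{proof}

\subsection{Moving one summand}

\begin{prop}\label{prop:split}
Given $\tau$ and $N$, there is an integer $n_0$ with the following property. Let $E=\bigoplus_{i=1}^rL_i\otimes I_{Z_i}$ have spread at most $\tau$, where the $L_i$ are line bundles and the $Z_i$ are finite subschemes. If some $Z_i$ has length at least $n_0$, then $c(E,\phi)\ge N$ for every nonzero Higgs field $\phi$.
\end{prop}

\begin{proof}
Suppose that $Z_1$ has the largest length, say $n$. The field $\phi$ extends to $F=\bigoplus L_i$, with entries $\phi_{ij}\in H^0(L_iL_j^{-1}K)$. Since $H$ is very ample, a nonzero entry has order at most $\kappa=\tau+|K\cdot H|$ at every point. Trivialize $K$ and the $L_i$ on an affine open set $U\supset Z_1$. As $\phi$ is not scalar, there are indices $i,j\ge2$ for which
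\[ G(u)=\phi_{1j}+u(\phi_{ij}-\delta_{ij}\phi_{11})-\delta_{ij}u^2\phi_{i1} \]
is a nonzero polynomial in $u$. Write its lowest term as $u^\nu g$, where $\nu\le2$. The function $g$ has order at most $\kappa$ everywhere.

We make two more choices. An ideal of colength at most $n$ in $\Oh_{X,p}$ contains an element of order at most $\sqrt{2n}$. So we can choose $b\in I_{Z_j}(U)$ of order at most $\sqrt{2n}$ at all points of $Z_1$. Next, put $\ell=2(N+e(\tau))+1$, where we take $N$ to be a positive integer. Let $A\subset\Oh(U)$ be the space of polynomials of degree less than $\ell$ in a function whose differential vanishes at no point of $Z_1$. Then $\dim A=\ell$, and the nonzero elements of $A$ have order less than $\ell$ at these points.

For $(u,Z')\in B=A\times U^{[n]}$, define
\[ E_{u,Z'}=\ker\Big(L_1\oplus\bigoplus_{l\ge2}L_l\otimes I_{Z_l}\to\Oh_{Z'},\quad (a_l)\mapsto a_1+ua_i\Big). \]
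This is a flat family of subsheaves of $F$ of finite colength, and $E_{0,Z_1}=E$. Over $U$, it contains the section $b(\mathbf e_j-\delta_{ij}u\,\mathbf e_1)$. If $\phi$ preserves the family over some $B$-scheme, then applying $\phi$ to this section gives
\begin{equation}\label{eq:W}
b\,G(u)|_{Z'}=0 .
\end{equation}
Let $W\subset B$ be the subscheme defined by \eqref{eq:W}.

We first compare $c(E,\phi)$ with the threshold of $W$. \'Etale locally, the family lifts to a map $B\to V$ with $(0,Z_1)\mapsto o$. Let $P_B\subset B\times\p^{e-1}$ be the pullback of $P$. After any base change, a Higgs field of the family extends uniquely to $F$, because the two sheaves agree outside a set of codimension two in each fiber. So $P_B$ is also the closed subscheme of $B\times\p^{e'-1}$ where a Higgs field of $F$ preserves the family. Here $e'\le e(\tau)$ is the dimension of the space of Higgs fields of $F$. In this second embedding, $P_B\cap(B\times\{[\phi]\})$ lies in $W$. Using (L1), (L3) and (L1) in turn, at the points over $(0,Z_1)$ given by $\phi$, we get
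\begin{align*}
c(E,\phi)&\ge\lct(B\times\p^{e-1},P_B)=\lct(B\times\p^{e'-1},P_B)+e-e'\\
&\ge\lct_{(0,Z_1)}(B,W)-e(\tau).
\end{align*}

Now blow up $\{u=0\}\subset B$. The exceptional divisor has discrepancy $\ell-1$. In a chart $u=su'$, the ideal of $W$ becomes $s^\nu\ga'$. For fixed $u'\ne0$ and $s=0$, the ideal $\ga'$ restricts to the ideal of $W_{b(u')^\nu g}$ in $U^{[n]}$. By (L1) and Lemma \ref{lem:hilb}, the threshold of $\ga'$ is at least $n/(3\sqrt n+2\ell+\kappa)$ at every point over $(0,Z_1)$. Since $\nu\le2$, it follows that
\[ \lct_{(0,Z_1)}(B,W)\ge\min\Big\{\frac{\ell-1}{2},\ \frac{n}{3\sqrt n+2\ell+\kappa}\Big\}. \]
For large $n$ the right side is $N+e(\tau)$.
\end{proof}

\section{Singularities of the stack of sheaves}

We now show that a sheaf with small $\rho(E,\phi)$ can be broken up in a controlled way, and deduce Theorem \ref{thm:main}(a). A sheaf is \textbf{generically generated} if its global sections span its generic stalk.

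\subsection{Producing subsheaves}

The next lemma uses Koll\'ar's method \cite{kol} of finding sections of a direct image from a vanishing theorem.

\begin{lem}\label{lem:linesub}
Let $G$ be a vector bundle of rank $s\le r$ such that $\sEnd(G)(MH)$ is generically generated. Then $G$ contains a line bundle of slope at least $\mu(G)-c$, where $c$ depends only on $M$.
\end{lem}

\begin{proof}
The bundle $G^{\otimes s}$ contains $\det G$, and $\sEnd(G)^{\otimes s}$ acts irreducibly on its generic stalk. So $G^{\otimes s}\otimes(\det G)^{-1}(sMH)$ is generically generated. After twisting $G$ by a line bundle, we may assume that $(\det G)(-sMH)$ is effective and that $c_1(G)$ lies in a finite set of numerical classes depending only on $M$. Then $\mathrm{Sym}^sG$ is generically generated.

Let $\p(G)$ be the bundle of one-dimensional quotients, with tautological class $\zeta$. Take a log resolution $W\to\p(G)$ of $|s\zeta|$ that is an isomorphism over the generic point of $X$, and let $h:W\to X$ be the projection. On $W$ we have $s\zeta\sim A+D$, where $A$ is free and $h$-big, and $D$ is effective with simple normal crossing support and does not dominate $X$. The sheaf
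\[ \mathcal F=h_*\Oh_W\Big(K_W+(s+1)\zeta-\Big\lfloor\frac{s+1}{s}D\Big\rfloor\Big) \]
is a subsheaf of $K\otimes\det G\otimes G$, and the two agree generically. For $j\ge1$, the divisor $\frac{s+1}{s}A+jh^*H$ is nef and big. The absolute and relative Kawamata--Viehweg theorems give $H^i(\mathcal F(jH))=0$ for $i,j\ge1$. The Hilbert polynomial of $\mathcal F$ has degree two, so $H^0(\mathcal F(jH))\ne0$ for some $j\in\{1,2,3\}$. Therefore $G$ contains $(K\otimes\det G)^{-1}(-3H)$.
\end{proof}

\begin{prop}\label{prop:structure}
Given $\tau$ and $N$, there is a constant $\tau'$ with the following property. Let $E=E_1\oplus\dots\oplus E_s$ be torsion-free of rank $r$ and spread at most $\tau$, with all $E_i\ne0$. Let $\phi$ be a nonzero Higgs field with $\rho(E,\phi)<N$. Then one of the following holds.
\begin{enumerate}[(i)]
\item Some $E_i$ has a saturated subsheaf $0\ne S\ne E_i$ with $\mu(S)\ge\mu(E)-\tau'$.
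\item We have $s=r$ and $\De(E^{\vee\vee})\le\tau'$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $F=E^{\vee\vee}=\bigoplus F_i$, and let $\gg$ be the $\C(X)$-algebra of endomorphisms of the generic stalk of $F$. Fix a nonzero section of $\Oh(H)$ and a nonzero map $K\to\Oh(m_0H)$. Then the spaces $B_m=\Hom(F,F(mH))$ form an increasing chain in $\gg$, and $\phi\in B_{m_0}$. Let $\gb_m\subset\gg$ be the $\C(X)$-subalgebra generated by $B_m$. It contains the projections $\pi_i$ onto the $F_i$. It is spanned by products of at most $r^2$ generators, so it has a basis contained in $B_{r^2m}$.

\smallskip
\emph{Step 1. There is $m_1\ge m_0$, depending only on $\tau$ and $N$, with $[\phi,\gg]\subset\gb_{m_1}$.}

Put $m_1=m_0+k$ with $k$ large, and suppose that the inclusion fails. Let $\sB$ and $\sW$ be the saturated subsheaves of $\sEnd F$ with generic stalks $\gb_{m_1}$ and $\{\psi:[\phi,\psi]\in\gb_{m_1}\}$. Then $\rk\sW\le r^2-1$. Let $C\in|kH|$ be a general curve, of genus $g$. Near $C$ we have $E=F$, and $\sB$ and $\sW$ are subbundles. Moreover, the map $\sEnd F/\sW\to(\sEnd F/\sB)\otimes K$ induced by $[\phi,-]$ is injective on $C$.

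The sequence $0\to E\to E(C)\to E(C)|_C\to0$ gives a boundary map
\[ \partial:H^0\big((\sEnd F)(C)|_C\big)\to\Ext^1(E,E), \]
which commutes with $[\phi,-]$. If $[\phi,\partial\psi]=0$, then $[\phi,\psi]$ lifts to $\Hom(E,E(K+C))$. The lift is a section of $\sB(K+C)$, so $\psi$ is a section of $\sW(C)|_C$. Consequently
\begin{equation}\label{eq:h0}
h^0\big((\sEnd F)(C)|_C\big)-h^0\big(\sW(C)|_C\big)<N .
\end{equation}

Put $\beta=k(\tau+|K\cdot H|)$. Since $C^2=2g-2-kK\cdot H$, Riemann--Roch shows that the first term is at least $r^2(g-1-\beta)$. Flenner's theorem, applied to the Harder--Narasimhan factors of $E$, gives $\mu_{\max}(\sEnd F|_C)\le k\tau$. Thus $\mu_{\max}(\sW(C)|_C)\le2g-1+\beta$.

A bundle on $C$ with this bound on $\mu_{\max}$ has $h^0\le(g+\beta)\cdot\mathrm{rank}$. Indeed, each semistable factor can be twisted by an effective divisor until its slope lies in $(2g-2+\beta,\,2g-1+\beta]$, and then its $H^1$ vanishes. So the left side of \eqref{eq:h0} is at least
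\[ r^2(g-1-\beta)-(r^2-1)(g+\beta)\ge g-r^2(1+2\beta). \]
As $g$ is quadratic in $k$ and $\beta$ is linear, this contradicts \eqref{eq:h0} for large $k$.

\smallskip
\emph{Step 2. For each $m$ there is $m^+\ge m$, depending only on $m$ and $\tau$, with the following property. If (i) fails for $\tau'=m^+$ and $\gb_{m^+}=\gb_m$, then the trace form of $\gg$ is nondegenerate on $\gb_m$.}

In this step, ``bounded'' means bounded in terms of $m$ and $\tau$. The kernel $\mathfrak r$ of the form is a two-sided ideal of $\gb_m$. Suppose that it is nonzero. The Gram matrix of a basis in $B_{r^2m}$ has entries in $H^0(\Oh(2r^2mH))$. By Cramer's rule, $\mathfrak r$ contains a nonzero element of $B_{m'}$, with $m'$ bounded. Multiplying by projections, we find a nonzero $\alpha:F_j\to F_i(m'H)$ in $\mathfrak r$.

The image of $\alpha$ has slope between $\mu(E)-\tau$ and $\mu(E)+\tau+m'H^2$. If $\alpha$ is not generically bijective, then its kernel in $F_j$ or its saturated image in $F_i$ gives a subsheaf as in (i), with $\tau'$ bounded. We choose $m^+$ large enough to exclude this.

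So $\det\alpha$ vanishes on an effective divisor $D$ of bounded degree $\delta$, and the adjugate of $\alpha$ is a map $F_i\to F_j(D-m'H)$. The divisor $\delta H-D$ is linearly equivalent to an effective one, as we see by pushing $D$ forward and pulling it back along a finite linear projection $X\to\p^2$. Hence a nonzero $\C(X)$-multiple of $\alpha^{-1}$ lies in $B_\delta$. If $m^+\ge\delta$, then $\alpha^{-1}\in\gb_m$, and so $\pi_j=\alpha^{-1}\alpha\in\mathfrak r$. This is impossible, since $\tr\pi_j\ne0$.

\smallskip
\emph{Step 3. Conclusion.}

Start from $m_1$ and iterate $m\mapsto m^+$. As $\dim\gg=r^2$, within $r^2$ steps we reach an $m$ with $\gb_{m^+}=\gb_m$. Write $\gb=\gb_m$. Both $m$ and $m^+$ are bounded in terms of $\tau$ and $N$. We may assume that (i) fails for $\tau'=m^+$, so that $\gg=\gb\oplus\gb^\perp$ by Step 2.

We have $[\gb,\gb^\perp]\subset\gb^\perp$ and $\phi\in\gb$. Together with Step 1, this gives $[\phi,\gb^\perp]=0$. The Lie algebra generated by $\gb^\perp$ is normalized by both $\gb$ and $\gb^\perp$, and its elements have trace zero. It is therefore an ideal of the simple Lie algebra $\mathfrak{sl}_r(\C(X))$. It commutes with the nonscalar element $\phi$, so it is zero. Thus $\gb=\gg$, and $(\sEnd F)(MH)$ is generically generated for $M=r^2m$.

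If some $F_i$ has rank at least two, Lemma \ref{lem:linesub} gives (i). Otherwise the $F_i$ are line bundles, and all the $F_i\otimes F_j^{-1}(MH)$ are effective of bounded degree. They then lie in finitely many numerical classes. Hence $\De(F)=-\sum_{i<j}(c_1(F_i)-c_1(F_j))^2$ is bounded, which is (ii).
\end{proof}

\subsection{Proof of terminality}

The degenerations that we use leave the semistable locus, so we prove a statement about all sheaves of bounded spread. Theorem \ref{thm:main}(a) is the case $\tau=0$.

\begin{thm}\label{thm:stack}
For every $\tau$ there is a constant $\De_1(\tau)$ such that every torsion-free sheaf $E$ of rank $r$, spread at most $\tau$ and discriminant at least $\De_1(\tau)$ is good.
\end{thm}

\begin{proof}
We prove the statement for direct sums $E=E_1\oplus\dots\oplus E_s$ of $s$ nonzero sheaves, for all $\tau$ at once, by descending induction on $s$. It is vacuous for $s=r+1$, and the case $s=1$ is the theorem.

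Put $N=5e(\tau)$, and suppose that $E$ is not good. By Proposition \ref{prop:criterion}, there is a nonzero Higgs field with $c(E,\phi)<N$. By Lemma \ref{lem:hessian}, Proposition \ref{prop:structure} applies.

In case (i), let $E'$ be obtained from $E$ by replacing $E_i$ with $S\oplus E_i/S$. It has the same determinant and discriminant as $E$. We have $\mu_{\max}(S)\le\mu(E)+\tau$ and $\mu(S)\ge\mu(E)-\tau'$. Likewise $\mu_{\min}(E_i/S)\ge\mu(E)-\tau$, and $\mu(E_i/S)-\mu(E)$ is bounded above. So the spread of $E'$ is bounded in terms of $\tau$. By induction, $E'$ is good if $\De(E)$ is large. Scaling the extension class shows that $E$ specializes to $E'$ in $\sT_Q$. As goodness is open, $E$ is good, a contradiction.

In case (ii), we have $E=\bigoplus L_i\otimes I_{Z_i}$, and
\[ \De(E)=\De(E^{\vee\vee})+2r\sum\operatorname{length}Z_i. \]
If $\De(E)$ is large, some $Z_i$ is long. Proposition \ref{prop:split} then gives $c(E,\phi)\ge N$, again a contradiction.
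\end{proof}

\section{Singularities of the good moduli space}

In this section we pass from sheaves to $M^\si(v)$, and prove parts (b) and (c) of Theorem \ref{thm:main}. From now on, $\De=\De(v)$ is assumed large in terms of $X$, $r$ and the polarizations that appear. We write $d=d(v)$, and treat connected components separately where necessary.

\subsection{Dimension estimates}

The first estimate is of a standard kind, compare \cite[Section 4.C]{HL}. We include it in the form that we need.

\begin{lem}\label{lem:walls}
Let $H'$ be ample and put $H_t=(1-t)H+tH'$. The sheaves of class $v$ in $\sT_Q$ that are $\mu_{H_t}$-semistable but not $\mu_{H_t}$-stable, for some rational $t\in[0,1]$, form a locus of dimension at most $d-r^2-2$.
\end{lem}

\begin{proof}
Such a sheaf is an extension $0\to F_1\to E\to F_2\to0$ of $\mu_{H_t}$-semistable sheaves of equal slope. The numbers $\ext^2(F_i,F_j)$ are bounded independently of $v$ and $t$. Indeed, the subsheaf of $\sHom(F_j,F_i)\otimes K$ generated by global sections has effective determinant of bounded $H_t$-degree, hence of bounded $H$-degree. Being globally generated, it has bounded $\mu_{\max}$, and the Le Potier--Simpson bound applies.

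Up to a bounded error, the stack of extensions with given numerical invariants therefore has dimension at most
\[ -\chi(F_1,F_1)-\chi(F_2,F_2)-\chi(F_2,F_1)=-\chi(E,E)+\chi(F_1,F_2). \]
Put $r_i=\rk F_i$, $\De_i=\De(F_i)$ and $\xi=c_1(F_2)/r_2-c_1(F_1)/r_1$. Then
\begin{align*}
\frac{\De}{r}&=\frac{\De_1}{r_1}+\frac{\De_2}{r_2}-\frac{r_1r_2}{r}\xi^2,\\
\frac{\chi(F_1,F_2)}{r_1r_2}&=\frac{\xi^2-K\cdot\xi}{2}-\frac{\De_1}{2r_1^2}-\frac{\De_2}{2r_2^2}+\chi(\Oh_X).
\end{align*}
The Bogomolov inequality gives $\De_i\ge0$. The Hodge index theorem gives $\xi^2\le0$ and $|K\cdot\xi|\le c\sqrt{-\xi^2}$, with $c$ independent of $t$. So $\chi(F_1,F_2)\to-\infty$ uniformly as $\De\to\infty$. Since $-\chi(E,E)=d-\chi(\Oh_X)$, the lemma follows.
\end{proof}

A sheaf outside this locus that is $\mu$-semistable for $H$ or for $H'$ is $\mu$-stable for both \cite[Lemma 4.C.5]{HL}.

\begin{prop}\label{prop:normal}
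The stack $\sM^\si_Q(v)$ is a normal lci of dimension $d$, in which the $\mu$-stable bundles are dense. In particular, $M^\si_Q(v)$ and $M^\si(v)$ are normal.
\end{prop}

\begin{proof}
Let $v_n=v+n[\Oh_x]$, so that $d(v_n)=d-2rn$. For $n\ge1$, let $\Sigma_n$ be the locus of sheaves $E$ for which $E^{\vee\vee}/E$ has length $n$. Let $\Sigma_n'$ be the locus of complexes $F\to E\to T[-1]$ for which $T$ has length $n$. Both loci have dimension at most
\[ \dim\sM^\mu_Q(v_n)+(r+1)n. \]
For $\Sigma_n$, this is because the scheme of length $n$ quotients of a rank $r$ bundle has dimension $(r+1)n$ \cite[Theorem 6.A.1]{HL}. For $\Sigma_n'$, the stack of sheaves of length $n$ has dimension $n$, and the extensions contribute $\ext^2(T,F)-\ext^1(T,F)=rn$.

We always have $\dim\sM^\mu_Q(v_n)\le d(v_n)+e(0)$. For $n\le e(0)+1$, the term $e(0)$ can be dropped, by Theorem \ref{thm:stack}. So $\Sigma_n$ and $\Sigma_n'$ have dimension at most $d-1$, and at most $d-2$ if $n\ge2$.

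For $E\in\sM^\si_Q(v)$, the group $\Ext^3(E,E)$ is dual to $\Hom(T,F\otimes K)=0$, and the higher groups vanish too. By Section \ref{sec:local}, every component of the stack has dimension at least $d$, and the stack is an lci if equality holds. The bounds above, Theorem \ref{thm:stack} and Lemma \ref{lem:walls} now give everything except normality.

For normality it remains to consider components of $\Sigma_1'$ of dimension $d-1$. At a general point of one, $F$ is locally free, by the same estimates for $v_1$, and the triangle $F\to E\to\Oh_p[-1]$ does not split. The derived dual of $E$ is then the kernel of a surjection $F^\vee\to\Oh_p$. This is a $\mu$-semistable sheaf of discriminant $\De$, hence good. Duality is an automorphism of the stack of perfect complexes, so $\sM^\si_Q(v)$ is normal at $E$. It is thus regular in codimension one, hence normal. Normality passes to good moduli spaces \cite[Theorem 4.16]{alp}.
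\end{proof}

\subsection{Gieseker models and the canonical class}

The walls for $v$ in the ample cone are locally finite \cite[Lemma 4.C.2]{HL}. Choose a small rational $\ep>0$ such that $H-\ep K$ is ample and every wall that meets the segment $\{H-tK:0<t\le\ep\}$ contains it. Then $\mu_H$-stable sheaves of class $v$ are $\mu_{H-\ep K}$-stable, and $\mu_{H-\ep K}$-semistable sheaves are $\mu_H$-semistable. Under $(*)$ we take $\ep=0$ instead.

Let $N$ be the Gieseker moduli space of class $v$ and determinant $Q$ for the polarization $H-\ep K$. By Proposition \ref{prop:normal}, the natural map
\[ \pi:N\to M^\si_Q(v) \]
is a birational morphism of projective schemes. By the choice of $\ep$, the stable summands of the points of $N$ satisfy \eqref{eq:descent} for $D=H$ and for $D=K$. So $\sL_D$ descends to a line bundle $L_D$ on $N$ for every integral combination $D$ of $H$ and $K$. We have $L_H=\pi^*L$. The $\mathbb Q$-line bundle $L_H-\ep L_K$ is nef, by Theorem \ref{thm:taj} for a multiple of $H-\ep K$.

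\begin{lem}\label{lem:N}
The scheme $N$ is Gorenstein with canonical singularities, and $K_N\equiv L_K$. Under $(*)$, the line bundle $\omega_N$ is pulled back from $M^\si_Q(v)$.
\end{lem}

\begin{proof}
The scheme $N$ is a good quotient of a locally closed subscheme of a Quot scheme. That subscheme has terminal, hence rational, singularities by Theorem \ref{thm:stack}. By Boutot's theorem \cite{bou}, $N$ has rational singularities. In particular, it is normal and Cohen--Macaulay.

Consider the line bundle $\omega=\det Rp_*R\sHom(\sE,\sE)$ on $\sM^\si_Q(v)$. At a polystable object $E=\bigoplus F_i^{\oplus m_i}$, an automorphism $(g_i)$ acts on it by $\prod\det(g_i)^{a_i}$, where
\[ a_i=\chi(E,F_i)-\chi(F_i,E)=-K\cdot\big(r\,c_1(F_i)-\rk(F_i)\,c_1(v)\big). \]
So $\omega$ descends to $N$, and under $(*)$ it descends to $M^\si_Q(v)$.

Over the $\mu$-stable locus of $N$, the stack is a gerbe banded by the $r$th roots of unity and an lci of the expected dimension. There $\omega$ is the determinant of the cotangent complex, so it is the canonical bundle. The complement of this locus in $N$ has codimension at least two, by Lemma \ref{lem:walls} and because stabilizers have dimension at most $r^2$. Hence $\omega_N$ is the descent of $\omega$. Gorenstein rational singularities are canonical \cite[Corollary 5.24]{KM}.

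Finally, every curve in $N$ lifts to the stack after a finite cover \cite[Lemma 5.4]{taj}. For a family $\sE$ over a smooth projective curve with $\det\sE=q^*Q$, Grothendieck--Riemann--Roch gives
\[ \deg\omega=\tfrac12\De(\sE)\cdot q^*K,\qquad \deg\sL_D=-r\ch_2(\sE)\cdot q^*D=\tfrac12\De(\sE)\cdot q^*D. \qedhere \]
\end{proof}

\begin{thm}\label{thm:rational}
The schemes $M^\si_Q(v)$ and $M^\si(v)$ have rational singularities. Under $(*)$ they are Gorenstein with canonical singularities, and the morphisms from the Gieseker spaces are crepant.
\end{thm}

\begin{proof}
Write $M=M^\si_Q(v)$. The divisor $-K_N$ is $\pi$-nef. If $\ep>0$, this is because $L_H-\ep L_K$ is nef and $L_H=\pi^*L$. If $\ep=0$, it follows from the last assertion of Lemma \ref{lem:N}. As $\pi$ is birational and $N$ is canonical, the relative Kawamata--Viehweg theorem \cite[Theorem 1-2-5, Remark 1-2-6]{KMM} gives $R^i\pi_*\Oh_N=0$ for $i>0$. Since $M$ is normal,
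\begin{equation}\label{eq:push}
R\pi_*\Oh_N=\Oh_M .
\end{equation}
Composing $\pi$ with a resolution of $N$ shows that $M$ has rational singularities.

In particular, $\omega_M=\pi_*\omega_N$. Under $(*)$, Lemma \ref{lem:N} and the projection formula show that $\omega_M$ is invertible and that $\omega_N=\pi^*\omega_M$. The statements for $M^\si(v)$ follow from Section \ref{sec:det}.
\end{proof}

\subsection{Proof of vanishing}

The polarizations $H$ and $kH-K$ are in general separated by many walls, so the line bundle $L_{kH-K}$ need not be nef on $N$. We work on a common resolution of the moduli spaces for the two polarizations.

\begin{thm}\label{thm:vanishing}
If $k\ge1$ and $kH-K$ is ample, then $L^k$ has no higher cohomology on $M^\si_Q(v)$ or on $M^\si(v)$. The required lower bound on $\De$ does not depend on $k$.
\end{thm}

\begin{proof}
Let $k_0$ be the least positive integer for which $H'=k_0H-K$ is ample, so that $k\ge k_0$. Apply the preceding results to a very ample multiple of $H'$. We obtain a Gieseker space $N'$ with Gorenstein canonical singularities. The stable summands of its points satisfy \eqref{eq:descent} for $H'$ and $K$, hence also for $H$. So $N'$ carries line bundles $L'_H$ and $L'_K$, with $K_{N'}\equiv L'_K$. The line bundle $L'_{H'}=k_0L'_H-L'_K$ is nef and big, since a multiple of it is the pullback of an ample line bundle under a birational morphism.

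By Lemma \ref{lem:walls}, $N$ and $N'$ are isomorphic in codimension one. Let $a:W\to N$ and $b:W\to N'$ be a common projective resolution. Then $a$ and $b$ have the same exceptional divisors, and
\[ b^*L'_H\sim a^*L_H+G,\qquad K_W\sim b^*K_{N'}+G' \]
for integral exceptional divisors $G$ and $G'$. We have $G'\ge0$ because $N'$ is canonical. Since $a^*L_H$ is nef, $-G$ is $b$-nef. So $G\ge0$, by the negativity lemma \cite[Lemma 3.39]{KM}.

Put $D=k\,a^*L_H+k_0G+G'$. Then
\[ D-K_W\equiv b^*L'_{H'}+(k-k_0)\,a^*L_H \]
is nef and big. Hence $H^i(W,D)=0$ and $R^ia_*\Oh(D)=0$ for $i>0$. Moreover $a_*\Oh(D)=L_H^k$, as $k_0G+G'$ is effective and exceptional. It follows that $H^i(N,L_H^k)=0$ for $i>0$, and \eqref{eq:push} gives the result for $M^\si_Q(v)$.

Now pull $L$ back along \eqref{eq:cover}. For $P\in\Pic^0X$, the class $u_H\cdot[P]-u_H$ is a $0$-cycle of degree zero. So the pullback restricts to $L$ on each $M^\si_Q(v)\times\{P\}$. By the seesaw principle, on each connected component it has the form $L\boxtimes\Theta$. The line bundle $\Theta$ on $\Pic^0X$ is ample because \eqref{eq:cover} is finite. The K\"unneth formula gives the vanishing on the cover. Finally, $L^k$ is a direct summand of the pushforward of its pullback, on the components of $M^\si(v)$ that are covered.
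\end{proof}

\section{Relationship to the Uhlenbeck compactification}

We finish by identifying $M^\si(v)$ with $\Uhl(v)$, and by describing it as a canonical model when $K$ is ample.

\begin{thm}\label{thm:iso}
For large $\De$, the morphism $\Phi:\Uhl(v)\to M^\si(v)$ is an isomorphism.
\end{thm}

\begin{proof}
For a line bundle $A$ on $M^\si(v)$, consider the pullback maps
\[ \Gamma(M^\si(v),A)\to\Gamma(\sM^\mu(v),A)\to\Gamma(\Gies(v),A). \]
The second map is restriction to the open substack of Gieseker-semistable sheaves. It is injective, because by Proposition \ref{prop:normal} the stack $\sM^\mu(v)$ is reduced and this substack is dense. The composition is bijective, because $\Gies(v)\to M^\si(v)$ is a proper birational morphism of normal schemes. So the first map is bijective. By Theorem \ref{thm:taj}(iii), $\Phi$ is induced by an isomorphism of section rings.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kodaira}]
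Suppose first that $H=mK$ with $m>0$. Then $(*)$ holds. By Lemma \ref{lem:N} and Theorem \ref{thm:rational}, the space $M=M^\si_Q(v)$ has canonical singularities, and $mK_M\equiv L$ is ample. So $M$ is the canonical model of the birationally equivalent space $\Gies_Q(v)$. For any other polarization, Lemma \ref{lem:walls} shows that the Gieseker space is birational to this one when $\De$ is large.
\end{proof}

\begin{rmk}\label{rmk:small}
Theorem \ref{thm:main}(b) fails without a hypothesis on $\De$. Let $X=C_1\times C_2$ be a product of curves of genus at least two, and let $v=2[\Oh_X]$. Let $U_i\subset M^\si(v)$ consist of the pullbacks of stable bundles of rank two and degree zero on $C_i$, twisted by elements of $\Pic^0X$. These bundles come from irreducible unitary representations, so they are $\mu$-stable. By the K\"unneth formula, their deformations are of the same form, so $U_i$ is open. The sets $U_1$ and $U_2$ are disjoint, and both have $\Oh_X^{\oplus2}$ in their closure. Hence two irreducible components of $M^\si(v)$ meet at this point, and $M^\si(v)$ is not normal.
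\end{rmk}

\end{document}
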